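# Variance reduction without replacement, and the exact complexity of smooth convex finite sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two questions about minimizing an average of $n$ smooth convex functions. First, variance reduction does not need independent sampling. SAGA with random reshuffling admits a step size of order $1/L$ and has complexity $O((n+\kappa)\log\frac1\varepsilon)$, where previous guarantees were of order $n\kappa\log\frac1\varepsilon$ or worse. When $n\gg\kappa$, its mean-square convergence exponent is asymptotically at least twice that of SAGA with independent sampling. An accelerated reshuffling method has complexity $O((n+\sqrt{n\kappa})\log\frac1\varepsilon)$. Second, we determine the randomized oracle complexity of smooth convex finite sums up to absolute constants. For $\varepsilon\lesssim LR^2/n$ it is $\Theta(n\log\log n+\sqrt{nLR^2/\varepsilon})$. Thus the $\log\log n$ in the best known upper bounds cannot be removed, and reshuffling attains the optimum.

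## 1. Introduction

We minimize $f=\frac1n\sum_{i=1}^n f_i$ over $\mathbb R^d$. Each $f_i$ is convex and $L$-smooth, and $f$ has a minimizer $x^*$ with value $f^*$. When $f$ is $\mu$-strongly convex we write $\kappa=L/\mu$. The components are never assumed to be strongly convex. The letters $c,C$ denote positive absolute constants, which may change from line to line.

SAGA [2] keeps a table $J_1,\dots,J_n$ of gradient estimates, with mean $m_t$ at step $t$. It picks an index $i$ and sets

$$
d_t=\nabla f_i(x_t)-J_i,\qquad x_{t+1}=x_t-\eta(d_t+m_t),\qquad m_{t+1}=m_t+\frac{d_t}{n},\qquad J_i\leftarrow\nabla f_i(x_t). \tag{1}
$$

Under *random reshuffling* (RR), each epoch of $n$ steps visits the indices in a fresh uniformly random order.

### 1.1 What was known

**Sampling.** Gower, Richtárik and Bach [1] explained SAGA as sketching of the Jacobian. With importance sampling they proved the complexity $(n+4\bar L/\mu)\log\frac1\varepsilon$, where $\bar L$ is the average smoothness constant. Their theory needs independent sketches, which make the gradient estimate unbiased.

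In experiments SAGA runs faster with RR [3, 4], but the guarantees for RR have been much weaker. Omitting the factor $\log\frac1\varepsilon$, they are as follows.

- Ying, Yuan and Sayed [3] proved $O(n\kappa^2)$ for SAGA with RR. Bounded-delay arguments, as in [5], give order $n\kappa$. Both require $\eta=O(1/(nL))$.
- Other variance-reduced shuffling methods reach $O(n\kappa)$, the cost of gradient descent [6–9]. See the table in [9].
- Better bounds were proved for SVRG in special cases: $O(\sqrt n\,\kappa^{3/2})$ for strongly convex components under a big-data condition [7], and fast rates for least squares with $n\gg\kappa$ [10].

Liu [11] recently proved that plain SGD with RR tolerates steps of order $1/L$. That theorem can be applied to the inner loop of unaccelerated SVRG, whose control variate is frozen. It does not cover SAGA, whose table changes at every step.

**Oracle complexity.** Suppose $f$ is only convex and $|x_0-x^*|\le R$. Woodworth and Srebro [12] proved the lower bound $\Omega(n+\sqrt{nLR^2/\varepsilon})$. The best upper bound is $O(n\log\log n+\sqrt{nLR^2/\varepsilon})$, due to Song, Jiang and Ma [13]; see also [14]. The gap is still recorded in [15].

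### 1.2 Results

For an arbitrary initial point $x_0$ and initial table $J^0$, put

$$
\mathcal E_0=|x_0-x^*|^2+n\eta\,(f(x_0)-f^*)+n^2\eta^2|m_0|^2+\eta^2\sum_i|J_i^0-\nabla f_i(x^*)|^2 .
$$

**Theorem 1 (SAGA with reshuffling).** Run SAGA with RR and $0<\eta\le c/L$. For every $k\ge1$,

$$
\mathbb E f\Big(\frac1{kn}\sum_{t<kn}x_t\Big)-f^*\le\frac{C\,\mathcal E_0}{\eta kn}.
$$

If $f$ is $\mu$-strongly convex, then

$$
\mathbb E|x_{kn}-x^*|^2\le C\exp\big(-ck\min\{1,n\eta\mu\}\big)\,\mathcal E_0 .
$$

In particular, $\eta=c/L$ gives complexity $O((n+\kappa)\log\frac1\varepsilon)$.

To compare sampling orders, define the asymptotic contraction factor per epoch,

$$
\varrho=\limsup_{T\to\infty}\big(\mathbb E|x_T-x^*|^2\big)^{n/T}.
$$

**Theorem 2 (comparison of sampling orders).** Let $f$ be $\mu$-strongly convex.

- **(a)** With RR, $\eta\le c/L$ and $n\eta\mu\ge C$, SAGA has $\varrho\le e^{-2}+C/(n\eta\mu)$.
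- **(b)** With independent uniform sampling and $n\ge2$, SAGA has $\varrho\ge(1-1/n)^n$ on every instance and for every $\eta>0$, unless $J_i^0=\nabla f_i(x^*)$ for all $i$.
- **(c)** Suppose the same order is used in every epoch, $n\ge C$ and $\eta\ge C/(nL)$. Then SAGA diverges on $f_1=\dots=f_n=Lx^2/2$ for almost every initialization.

For $n\gg\kappa$, the factor is therefore at most about $e^{-2}$ with RR and at least about $e^{-1}$ with independent sampling. By (c), no analysis valid for arbitrary orders can prove Theorem 1.

**Theorem 3 (acceleration with reshuffling).** The method of Section 5 accesses the data only through reshuffled passes, uses $O(d)$ working memory, and evaluates $3n$ gradients per round. If $|y_0-x^*|\le R$, its output after $k$ rounds satisfies

$$
\mathbb E f(y_k)-f^*\le\frac{7LR^2}{nA_k},\qquad\text{where } A_0=\frac1n,\quad A_{k+1}=A_k+\sqrt{A_k}.
$$

For strongly convex $f$, a restarted version has complexity $O((n+\sqrt{n\kappa})\log\frac1\varepsilon)$.

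The last bound matches the accelerated rate known for independent sampling [16].

Now consider arbitrary randomized algorithms. A query $(i,x)$, with $x\in\mathbb R^d$ unrestricted, returns $f_i(x)$ and $\nabla f_i(x)$. Put $\rho=LR^2/\varepsilon$. Let $\mathcal N(n,\rho)$ be the least query budget that guarantees $\mathbb E f(\hat x)-f^*\le\varepsilon$ in every dimension, on every instance with a minimizer of norm at most $R$.

**Theorem 4 (exact oracle complexity).** Let $k^*$ be the least integer $k\ge1$ with $n^{2^{-k}}\le\max\{2,n/\rho\}$. For all $n\ge1$ and $\rho\ge2^{14}$,

$$
\mathcal N(n,\rho)=\Theta\big(nk^*+\sqrt{n\rho}\big),
$$

and the method of Theorem 3 attains this bound. In particular, if also $n\ge4$ and $\rho\ge n/2$, then

$$
\mathcal N=\Theta\Big(n\log\log n+\sqrt{nLR^2/\varepsilon}\Big).
$$

**Importance sampling.** Suppose $f_i$ is $L_i$-smooth with $L_i>0$. Replace it by $n_i=\lceil L_i/\bar L\rceil$ copies of $\frac{n'}{nn_i}f_i$, where $n'=\sum_i n_i\le2n$. The average is unchanged and each copy is $2\bar L$-smooth. Theorem 1 then gives the rate $O((n+\bar L/\mu)\log\frac1\varepsilon)$ of [1] by reshuffling the copies.

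**Scope.** We treat smooth unconstrained problems. The step-size constant that our proof gives for SAGA is very small, and we have not optimized it. The constants in Theorem 3 are explicit and moderate.

## 2. Preliminaries and the swap coupling

A convex $L$-smooth function $\phi$ satisfies

$$
\frac1{2L}|\nabla\phi(x)-\nabla\phi(y)|^2\le\phi(y)-\phi(x)-\langle\nabla\phi(x),y-x\rangle\le\frac L2|x-y|^2, \tag{2}
$$

and $x\mapsto x-\eta\nabla\phi(x)$ is nonexpansive for $0\le\eta\le2/L$.

We use a coupling from the analysis of SGD without replacement [17, 18, 11]. Condition on the state at the start of an epoch, and number its steps $0,\dots,n-1$. Let $\pi$ be its permutation. Independently draw $\tau$ uniformly from $[0,1)$ and $t'$ uniformly from $\{0,\dots,n-1\}$. Put

$$
t=\lfloor n\tau\rfloor,\qquad i=\pi_t .
$$

Write $\mathbb E$ for expectation over $\pi$, and $\bar{\mathbb E}$ for expectation over $(\pi,\tau,t')$.

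Let $\pi'$ be $\pi$ with positions $t$ and $t'$ exchanged. Primes on iterates and gradients refer to the epoch run with $\pi'$ from the same state. The triple $(\pi',\tau,t')$ has the same law as $(\pi,\tau,t')$, and $i=\pi'_{t'}$. This gives two facts.

- **(S1)** The pair $(\pi',\tau)$ has the law of $(\pi,\tau)$. The index $i$ is uniform and independent of $(\pi',\tau)$.
- **(S2)** For any vectors $d_0,\dots,d_{n-1}$ determined by the permutation, the sum $D=|d_t|+|d_{t'}|+|d'_t|+|d'_{t'}|$ satisfies $\bar{\mathbb E}D^2\le16\,\bar{\mathbb E}|d_t|^2$.

## 3. Proof of Theorem 1

Reshuffling biases SAGA in two ways. First, the current index is correlated with the current iterate. The coupling shows that this effect is small (Lemma 5). Second, the unvisited table entries have expected value $m_0$, while (1) adds back the current mean $m_t$. This drift is not small when $\eta\gg1/(nL)$. We control it by a deterministic energy inequality (Lemma 6).

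### 3.1 Normalization and interpolation

Replace $f_i(x)$ by $f_i(x^*+x)-f_i(x^*)-\langle\nabla f_i(x^*),x\rangle$. Replace $x_t$ by $x_t-x^*$ and $J_i$ by $J_i-\nabla f_i(x^*)$. This preserves (1), so we may assume

$$
x^*=0,\qquad f_i\ge f_i(0)=0,\qquad|\nabla f_i|^2\le2Lf_i .
$$

Fix one epoch, and let $J$ be the table at its start. Put

$$
h=n\eta,\qquad u_l=\nabla f_{\pi_l}(x_l),\qquad S=\frac1n\sum_j|J_j|^2,\qquad S^+=\frac1n\sum_l|u_l|^2,\qquad\sigma^2=S+\mathbb ES^+ .
$$

Each index is visited once. Hence $d_l=u_l-J_{\pi_l}$, and $S^+$ is the value of $S$ in the next epoch. Every table entry during the epoch is some $J_j$ or $u_l$. Therefore $\bar{\mathbb E}|d_t|^2\le2\sigma^2$ and $\bar{\mathbb E}|m_t|^2\le\sigma^2$.

Let $M:[0,1]\to\mathbb R^d$ be piecewise linear with $M(l/n)=hm_l$. For paths, subscripts $0$ and $1$ denote endpoint values and $\|\cdot\|$ is the $L^2[0,1]$ norm. Under $\bar{\mathbb E}$, paths are evaluated at $\tau$. Define

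$$
\dot Z=-M,\qquad X=Z-M,\qquad\dot Y=a(X-Y),\qquad G=\dot M+M_0, \tag{3}
$$

with $Z_0=x_0+(h-\eta/2)m_0$. The absolute constant $a>1$ is chosen in Lemma 6. The moving average $Y$ starts at the initial iterate in the first epoch and is carried continuously from one epoch to the next.

Induction using (1) gives $X(l/n)=x_l-\frac\eta2m_l$. Thus $X$ and $Z$ are also continuous across epochs. For $\tau$ in the $t$-th cell,

$$
G/h=u_t-(J_i-m_0),\qquad|X(\tau)-x_t|\le2\eta(|d_t|+|m_t|).
$$

In particular,

$$
\bar{\mathbb E}|X-x_t|^2\le C\eta^2\sigma^2. \tag{4}
$$

### 3.2 Removing the correlation

**Lemma 5.** Let $\eta L\le c$. Let $\omega:[0,1]\to[0,1]$ be a deterministic continuous weight, and let $v$ be either the zero path or $Y$. Then

$$
h^{-1}\,\bar{\mathbb E}\,\omega\langle G,X-v\rangle\ge\bar{\mathbb E}\,\omega[f(X)-f(v)]-C\eta L\,\bar{\mathbb E}[f(X)+f(v)]-C\eta S, \tag{5}
$$

$$
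\mathbb ES^+\le16L\,\bar{\mathbb E}f(X)+S/20, \tag{6}
$$

$$
\bar{\mathbb E}f(x_t)\le C\big(\bar{\mathbb E}f(X)+\eta S\big). \tag{7}
$$

*Proof.* With $z_l=x_l+hm_l$, the iteration becomes

$$
x_{l+1}=x_l-\eta d_l+\frac{x_l-z_l}n,\qquad z_{l+1}=z_l+\frac{x_l-z_l}n .
$$

Let $\delta_l=|x_l-x_l'|+|z_l-z_l'|$. At a position $l\notin\{t,t'\}$, both runs apply the same nonexpansive map $x\mapsto x-\eta(\nabla f_{\pi_l}(x)-J_{\pi_l})$. Hence

$$
\delta_{l+1}\le(1+2/n)\,\delta_l+\eta(|d_l|+|d_l'|)\,\mathbf 1_{l\in\{t,t'\}},
$$

and $\max_l\delta_l\le e^2\eta D$.

It follows that $|M-M'|\le e^2\eta D$ on $[0,1]$. By (3), both $|X-X'|$ and $|Y-Y'|$ are then at most $2e^2\eta D$. So for $Q\in\{X,Y\}$, (S2) gives

$$
\bar{\mathbb E}|Q-Q'|^2\le C\eta^2\sigma^2. \tag{8}
$$

By (S1), $\bar{\mathbb E}\,\omega\langle J_i-m_0,Q'\rangle=0$. Cauchy–Schwarz and (8) give

$$
\big|\bar{\mathbb E}\,\omega\langle J_i-m_0,Q\rangle\big|\le C\eta\sigma^2. \tag{9}
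$$

Also by (S1), $\bar{\mathbb E}\,\omega f_i(Q')=\bar{\mathbb E}\,\omega f(Q)$. Smoothness and $\eta L\le1$ give

$$
|f_i(Q)-f_i(Q')|\le\frac\eta2|\nabla f_i(Q')|^2+\frac1\eta|Q-Q'|^2\le\eta Lf_i(Q')+\frac1\eta|Q-Q'|^2 .
$$

Therefore

$$
\big|\bar{\mathbb E}\,\omega[f_i(Q)-f(Q)]\big|\le\eta L\,\bar{\mathbb E}f(Q)+C\eta\sigma^2. \tag{10}
$$

We have $|u_t|^2\le4Lf_i(X)+2L^2|X-x_t|^2$. By (4) and (10),

$$
\mathbb ES^+\le8L\,\bar{\mathbb E}f(X)+C\eta L\,(S+\mathbb ES^+).
$$

For small $c$ this proves (6). It also gives

$$
\sigma^2\le C\big(L\,\bar{\mathbb E}f(X)+S\big). \tag{11}
$$

Convexity and smoothness of $f_i$ give

$$
\langle u_t,X-v\rangle\ge f_i(X)-f_i(v)-\tfrac L2|X-x_t|^2 .
$$

Combining this with (4) and (9)–(11) proves (5). Finally, $f(x_t)\le2f(X)+L|X-x_t|^2$, so (4) and (11) prove (7). ∎

### 3.3 An energy inequality

The next lemma tests $G$ against both the minimizer $0$ and the moving average $Y$. Testing against averages of the past is the idea behind Zames–Falb multipliers in control theory (see [19]). Here the weights also depend on the position within the epoch.

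**Lemma 6.** There are absolute constants $a>1$, $0<\Gamma\le a/12$ and $\lambda_0,c_1,c_2>0$ with the following property. Put

$$
w(\tau)=\tfrac32-\tau,\qquad\lambda(\tau)=\lambda_0+\Gamma\tau,\qquad V=\tfrac18|X+Z|^2+c_1|X-Y|^2+c_2|Y-Z|^2 .
$$

For every Lipschitz path $M$ and every solution of (3),

$$
\int_0^1\big\langle G,\;wX+\lambda(X-Y)\big\rangle\le V_0-V_1-|X_1-Y_1|^2-|Y_1-Z_1|^2 .
$$

*Proof.* Write $a=b+1$ with $b\ge1$. Set $p=X-Y$ and $s=Y-Z$. Then

$$
M=-(p+s),\qquad bp=\dot s+s,\qquad G=-\dot p-(\dot s+s_0+p_0).
$$

Let $N^2=|s_0|^2+\|\dot s\|^2$. Then $\sup|s|^2\le2N^2$ and $b\|p\|\le3N$. We estimate three integrals.

*First integral.* Let $r(\tau)=-(1-\tau)(2-\tau)/2$, so that $\dot r=w$. The path $P=Z-wM-rM_0$ satisfies $\dot P=-wG$. At both endpoints it equals $Z-M/2=(X+Z)/2$. Since $X=P+(w-1)M+rM_0$,

$$
\int w\langle G,X\rangle=\tfrac12|P_0|^2-\tfrac12|P_1|^2+\int\big\langle\dot M+M_0,\;w(w-1)M+wrM_0\big\rangle .
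$$

Integrate the terms containing $\dot M$ by parts. The coefficients are fixed polynomials, so the last integral is at most $C(|M_0|^2+|M_1|^2+\|M\|^2)$. Hence, for an absolute constant $C_1$ that does not depend on $b$,

$$
\int w\langle G,X\rangle\le\tfrac12|P_0|^2-\tfrac12|P_1|^2+C_1\big(|p_0|^2+|p_1|^2+N^2\big). \tag{12}
$$

*Second integral.* Using $bp=\dot s+s$,

$$
b\int\langle G,p\rangle=\frac b2\big(|p_0|^2-|p_1|^2\big)+\frac12\big(|s_0|^2-|s_1|^2\big)-\|\dot s\|^2-\Big\langle s_0+p_0,\int(\dot s+s)\Big\rangle .
$$

Now $\int(\dot s+s)=s_0+\int(2-\tau)\dot s$ and $\int(2-\tau)^2=7/3$. Thus

$$
\|\dot s\|^2+\Big\langle s_0,\int(\dot s+s)\Big\rangle\ge N^2-\sqrt{7/3}\,|s_0|\,\|\dot s\|\ge N^2/5 .
$$

The inner product with $p_0$ has absolute value at most $3N|p_0|\le N^2/10+23|p_0|^2$. Therefore

$$
b\int\langle G,p\rangle\le\frac b2\big(|p_0|^2-|p_1|^2\big)+\frac12\big(|s_0|^2-|s_1|^2\big)-\frac{N^2}{10}+23|p_0|^2. \tag{13}
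$$

*Third integral.* Integrating by parts and using $\|p\|\le3N/b$,

$$
\begin{aligned}
\int\tau\langle G,p\rangle&\le-\tfrac12|p_1|^2+\tfrac12\|p\|^2+(2N+|p_0|)\|p\|\\
&\le-\tfrac12|p_1|^2+\frac{12}b\big(N^2+|p_0|^2\big).
\end{aligned} \tag{14}
$$

Choose, in this order,

$$
\Lambda=10(C_1+3),\qquad\beta=C_1+23\Lambda+1,\qquad\Gamma=2(C_1+\beta+1),\qquad b=12\Gamma .
$$

Add (12), $\Lambda$ times (13), and $\Gamma$ times (14). Apart from the displayed differences of endpoint values, the right side equals

$$
\beta|p_0|^2-(\beta+1)|p_1|^2-2N^2 .
$$

Since $2N^2\ge|s_1|^2$, the lemma holds with $\lambda_0=\Lambda b$, $c_1=\Lambda b/2+\beta$ and $c_2=\Lambda/2$. ∎

### 3.4 The Lyapunov function

Let $\tilde\lambda=\lambda+\frac14$, $\alpha=\tilde\lambda(0)/a$ and $\gamma=\Gamma/a\le\frac1{12}$. Since $w\ge\frac12$ and $f\ge0$,

$$
wf(X)+\lambda[f(X)-f(Y)]\ge\tfrac14f(X)+\tfrac14f(Y)+\tilde\lambda[f(X)-f(Y)].
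$$

Convexity gives $\frac d{d\tau}f(Y)\le a[f(X)-f(Y)]$. Integrating by parts,

$$
\int\tilde\lambda[f(X)-f(Y)]\ge\alpha[f(Y_1)-f(Y_0)]+\gamma f(Y_1)-\gamma\int f(Y).
$$

Take expectations in Lemma 6. Bound its left side from below by applying (5) twice: with weight proportional to $w$ and $v=0$, and with weight proportional to $\lambda$ and $v=Y$. For small $c$, the errors proportional to $\eta L$ are absorbed by $\frac14\bar{\mathbb E}f(X)+(\frac14-\gamma)\bar{\mathbb E}f(Y)$. For an absolute constant $C_2$ we obtain

$$
\mathbb E\big[V_1+(\alpha+\gamma)hf(Y_1)+|X_1-Y_1|^2+|Y_1-Z_1|^2\big]+\frac h5\bar{\mathbb E}f(X)\le V_0+\alpha hf(Y_0)+C_2h\eta S .
$$

After decreasing $c$ again, (6) gives

$$
3C_2h\eta\,\mathbb ES^+\le\frac h{30}\bar{\mathbb E}f(X)+\frac{C_2}2h\eta S .
$$

At an epoch boundary define $\Psi=V+\alpha hf(Y)+2C_2h\eta S$, using the table at that boundary. Also put

$$
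\mathcal D=|X_1-Y_1|^2+|Y_1-Z_1|^2+\gamma hf(Y_1)+C_2h\eta S^+ .
$$

Adding the last two inequalities yields

$$
\mathbb E[\Psi_1+\mathcal D]+\frac h6\bar{\mathbb E}f(X)+\frac{C_2}2h\eta S\le\Psi_0. \tag{15}
$$

At the start of the run, $\Psi\le C\mathcal E_0$. Summing (15) over epochs and using (7) gives $\eta\sum_{t<kn}\mathbb Ef(x_t)\le C\mathcal E_0$. Jensen's inequality proves the first claim of Theorem 1.

If $f$ is strongly convex, then $|Y_1|^2\le2f(Y_1)/\mu$. Also $V\le C(|Y|^2+|X-Y|^2+|Y-Z|^2)$. Hence $\mathcal D\ge c\min\{1,h\mu\}\Psi_1$, and (15) gives

$$
\big(1+c\min\{1,h\mu\}\big)\,\mathbb E\Psi_1\le\Psi_0 .
$$

At an epoch boundary the iterate is $x=X+(Z-X)/(2n)$. Since $V$ is positive definite, $|x|^2\le CV\le C\Psi$. This proves the second claim. ∎

## 4. Proof of Theorem 2

We keep the normalization of Section 3.1.

**(a)** Let $H=h\mu$ and $\omega=1+19\tau$. From $\dot Z=X-Z$,

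$$
|Z(\tau)|\le e^{-\tau}|Z_0|+\|X\|. \tag{16}
$$

We have $G=-\dot X+M_0-M$ and $M=Z-X$. Integration by parts and (16) give

$$
\int\omega\langle G,X\rangle\le\tfrac12|X_0|^2-10|X_1|^2+C\|X\|\big(|X_0|+|Z_0|+\|X\|\big).
$$

For small $c$ and an absolute constant $C_3$, (5) and (6) give

$$
\bar{\mathbb E}\,\omega\langle G,X\rangle\ge\tfrac34h\,\bar{\mathbb E}f(X)-C_3h\eta S,\qquad20C_3h\eta\,\mathbb ES^+\le\tfrac14h\,\bar{\mathbb E}f(X)+C_3h\eta S .
$$

At epoch boundaries put $U=|X|^2+2C_3h\eta S$. Combine the last three inequalities with $h\,\bar{\mathbb E}f(X)\ge\frac H2\mathbb E\|X\|^2$ and Young's inequality. For $H\ge C$ this gives

$$
10\,\mathbb EU_1+\frac H8\mathbb E\|X\|^2\le U_0+\frac CH|Z_0|^2 .
$$

For $H\ge16$, (16) gives $|Z_1|^2\le(1+16/H)e^{-2}|Z_0|^2+\frac H8\|X\|^2$. Since $\frac1{10}<e^{-2}$,

$$
\mathbb E\big[10U_1+|Z_1|^2\big]\le(e^{-2}+C/H)\big(10U_0+|Z_0|^2\big).
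$$

Each SAGA step is a Lipschitz map of $(x,J)$ fixing the origin. So throughout an epoch, $|x_l|^2$ is at most $10U_0+|Z_0|^2$ times a factor depending only on $n,\eta,L$. This proves (a).

**(b)** Choose $j$ with $J_j^0\ne0$. With probability $n^{-2}(1-1/n)^T$, index $j$ is avoided for the first $T$ steps and then drawn twice. On this event,

$$
d_T=\nabla f_j(x_T)-J_j^0,\qquad d_{T+1}=\nabla f_j(x_{T+1})-\nabla f_j(x_T).
$$

By (1), $x_{T+2}-2x_{T+1}+x_T=-\eta\big(d_{T+1}-(1-\frac1n)d_T\big)$. Since $|\nabla f_j(x)|\le L|x|$,

$$
\eta(1-1/n)|J_j^0|\le(4+3\eta L)\max_{0\le l\le2}|x_{T+l}| .
$$

Thus $\sum_{l=0}^2\mathbb E|x_{T+l}|^2\ge\delta(1-1/n)^T$ for some $\delta>0$ independent of $T$. This proves (b).

**(c)** With a fixed order, the iteration is

$$
x_{t+1}=x_t-\eta L\Big(x_t-x_{t-n}+\frac1n\sum_{l=1}^nx_{t-l}\Big),
$$

where $x_{-n},\dots,x_{-1}$ encode the initial table. Put $H=n\eta L$ and $\zeta=1+s/n$, with complex $s$ near $2\pi\mathrm i$. The sequence $\zeta^t$ solves the recursion exactly when

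$$
(1+s/n)^{-n}=1+\frac{s^2}{H(s+1)} .
$$

As $n,H\to\infty$, the difference of the two sides tends to $e^{-s}-1$ uniformly near $2\pi\mathrm i$. By Hurwitz's theorem there is a root $s\to2\pi\mathrm i$. Along these roots,

$$
\operatorname{Re}\frac{s^2}{s+1}\to-\frac{4\pi^2}{1+4\pi^2}<0 .
$$

So for all large $n$ and $H$ we have $|\zeta|^{-n}<1$, that is, $|\zeta|>1$. The initializations with bounded orbits therefore form a proper linear subspace. ∎

## 5. Proof of Theorem 3

The method combines the momentum of [16, 20] and the weights of [13] with a reshuffled SVRG pass. Start from $z_0=y_0$. In round $k$, write $y=y_k$ and $z=z_k$, and do the following.

1. Set $\theta=\sqrt{A_k}/A_{k+1}$, $\eta=(1-\theta)/(12L)$ and $x_0=(1-\theta)y+\theta z$.
2. Compute $\nabla f(y)$ in one pass.
3. Draw a fresh permutation $\pi$. For $l=0,\dots,n-1$, set
$$
d_l=\nabla f_{\pi_l}(x_l)-\nabla f_{\pi_l}(y),\qquad g_l=d_l+\nabla f(y),\qquad x_{l+1}=x_l-\eta g_l .
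$$
4. Set $y_{k+1}=\frac1n\sum_{l=1}^nx_l$ and $z_{k+1}=z+(x_n-x_0)/\theta$.

Condition on $y$ and $z$, and define

$$
\phi_j(x)=f_j(x)-f_j(y)-\langle\nabla f_j(y),x-y\rangle,\qquad\tilde f_j(x)=f(y)+\langle\nabla f(y),x-y\rangle+\phi_j(x).
$$

The $\tilde f_j$ are convex and $L$-smooth, and their average is $f$. Step 3 takes gradient steps on them.

Use the coupling of Section 2, and let $e=x'_{t+1}-x_{t+1}$. Nonexpansiveness gives $|e|\le\eta D$. So $\bar{\mathbb E}|e|^2\le16\eta^2\,\bar{\mathbb E}|d_t|^2$ by (S2). By (S1),

$$
\bar{\mathbb E}f(x_{t+1})=\bar{\mathbb E}\big[f(y)+\langle\nabla f(y),x_{t+1}-y\rangle+\phi_i(x'_{t+1})\big].
$$

Apply smoothness of $\phi_i$ at $x_t$, where its gradient is $d_t$. Since $x'_{t+1}-x_t=e-\eta g_t$ and $\eta L\le\frac1{12}$,

$$
\begin{aligned}
\bar{\mathbb E}f(x_{t+1})&\le\bar{\mathbb E}\big[\tilde f_i(x_t)-\eta|g_t|^2+\langle d_t,e\rangle+L|e|^2+L\eta^2|g_t|^2\big]\\
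&\le\bar{\mathbb E}\big[\tilde f_i(x_t)-\tfrac\eta2|g_t|^2+6\eta|d_t|^2\big].
\end{aligned} \tag{17}
$$

Let $v=(1-\theta)y+\theta x^*$. Apply the lower bound in (2) to the pair $(x_t,y)$, and convexity to the pair $(x_t,x^*)$. This gives

$$
\tilde f_i(x_t)\le(1-\theta)\tilde f_i(y)+\theta\tilde f_i(x^*)+\langle g_t,x_t-v\rangle-\frac{1-\theta}{2L}|d_t|^2 .
$$

Substitute this into (17). The terms in $|d_t|^2$ cancel. The terms in $g_t$ telescope, because

$$
\langle g_t,x_t-v\rangle-\frac\eta2|g_t|^2=\frac{|x_t-v|^2-|x_{t+1}-v|^2}{2\eta}.
$$

We have $x_0-v=\theta(z_k-x^*)$ and $x_n-v=\theta(z_{k+1}-x^*)$. Jensen's inequality now gives

$$
\mathbb Ef(y_{k+1})-f^*\le(1-\theta)(f(y_k)-f^*)+\frac{6L\theta^2}{n(1-\theta)}\Big(|z_k-x^*|^2-\mathbb E|z_{k+1}-x^*|^2\Big).
$$

The weights satisfy $A_{k+1}(1-\theta)=A_k$ and $A_{k+1}\theta^2=1-\theta$. Hence

$$
\mathbb E\Big[A_k(f(y_k)-f^*)+\frac{6L}n|z_k-x^*|^2\Big]\quad\text{is nonincreasing in }k, \tag{18}
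$$

for any choice of $A_0>0$. Taking $A_0=1/n$ and using $f(y_0)-f^*\le LR^2/2$ proves the first claim.

The recursion for $A_k$ has three elementary properties:

$$
A_{k+1}\ge\sqrt{A_k};\qquad A_k\le1\ \Rightarrow\ A_{k+1}\ge2A_k;\qquad A_k\ge1\ \Rightarrow\ \sqrt{A_{k+1}}\ge\sqrt{A_k}+\tfrac13. \tag{19}
$$

For strongly convex $f$, take $A_0=1$. Then (18) and (19) give

$$
\mathbb Ef(y_k)-f^*\le\frac{1+12\kappa/n}{(1+k/3)^2}\,(f(y_0)-f^*).
$$

Restarting every $O(1+\sqrt{\kappa/n})$ rounds halves the expected error each time. ∎

## 6. Proof of Theorem 4

**Upper bound.** By (19), $A_k\ge n^{-2^{-k}}$, so $A_{k^*}\ge\min\{\frac12,\rho/n\}$. Three more rounds give $A_k\ge\min\{1,8\rho/n\}$. A further $\lceil3\sqrt{7\rho/n}\,\rceil$ rounds give $A_k\ge7\rho/n$. Theorem 3 then yields error at most $\varepsilon$ with $O(nk^*+\sqrt{n\rho})$ queries.

**Lower bound.** We prove the following.

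**Proposition 7.** Let $K\ge1$ be an integer.

- **(A)** Suppose $K=1$ or $n^{2^{1-K}}\ge16$. Every randomized algorithm making fewer than $Kn/16$ queries has expected error at least $2^{-13}LR^2\,n^{-1+2^{1-K}}$ on some instance.
- **(B)** Every randomized algorithm making at most $Kn/2$ queries has expected error greater than $LR^2/(392nK^2)$ on some instance.

Part (A) is the new bound. Part (B) is the rate of [12], which we reprove for unrestricted query points.

We first deduce the theorem. If $k^*\le4$, apply (A) with $K=1$. Otherwise let $K=k^*-4$ and $B=\max\{2,n/\rho\}$. Minimality of $k^*$ gives $n^{2^{1-K}}>B^{16}\ge2^{15}B$, so (A) applies. In both cases the error in (A) exceeds $\varepsilon$. Hence $\mathcal N\ge nk^*/80$.

If $\rho<392n$, this is already $\Omega(\sqrt{n\rho})$. Otherwise apply (B) with $K=\lfloor\sqrt{\rho/(392n)}\rfloor$.

It remains to prove Proposition 7. The notation below is independent of Sections 2–5. Rescaling preserves the ratio of the error to $LR^2$, so we may use convenient values of $L$ and $R$. We use random hidden directions as in [12], local smoothing as in [21], and norm "walls" in the spirit of [22].

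### 6.1 Gates

For convex $\phi$, let $\operatorname{env}\phi(x)=\min_y\{\phi(y)+\frac12|x-y|^2\}$ be its Moreau envelope. It is convex and $1$-smooth, and it depends only on the variables on which $\phi$ depends.

Let $\ell$ be affine and $W$ convex, both $G$-Lipschitz with $G>0$, and let $b\ge3G^2$. We call

$$
\psi=\operatorname{env}\max\{\ell,W\}
$$

a *gate* with margin $b$. It is *open* at $x$ if $\ell(x)\ge W(x)+b$. It is *closed* at $x$ if $W(x)\ge\ell(x)+b$.

**Lemma 8.** Everywhere $\psi\ge\operatorname{env}\ell=\ell-\frac12|\nabla\ell|^2$, with equality where the gate is open. If the gate is closed at $x$, then $\psi=\operatorname{env}W$ near $x$, and $\psi(x)\ge\operatorname{env}\ell(x)+b/2$.

*Proof.* The first inequality is monotonicity of the envelope. For a $G$-Lipschitz convex function, the minimizer defining the envelope lies within distance $G$ of the argument. On the ball of radius $3G/2$ about $x$, the function $W-\ell$ differs from its value at $x$ by at most $3G^2\le b$. So the maximum equals $\ell$ on this ball if the gate is open, and $W$ if it is closed. This gives both equalities. In the closed case, $\operatorname{env}W(x)\ge W(x)-G^2/2\ge\ell(x)+b/2$. ∎

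Write $x=(x_{k,i})_{k\le K,\,i\le n}$ with blocks $x_{k,i}\in\mathbb R^q$. Call $x_k=(x_{k,i})_{i\le n}$ *level* $k$. Draw independent, uniformly random standard basis vectors $a_{k,i}\in\mathbb R^q$, and set $\xi_{k,i}(x)=\langle a_{k,i},x_{k,i}\rangle$. All quantities at level $K+1$ are zero. For fixed $x$ and $\delta>0$,

$$
\mathbb P\big(|\xi_{k,i}(x)|>\delta|x_{k,i}|\big)\le\frac1{q\delta^2}. \tag{20}
$$

In both constructions, $f_i$ is a linear function plus $\sum_{k=1}^K\psi_{k,i}$. The gate $\psi_{k,i}$ has margin $b_k$ and depends only on levels $k$ and $k+1$. Within $f_i$, gates of the same parity act on disjoint variables, so $f_i$ is convex and $2$-smooth.

In each case we will check two properties:

1. Replacing every gate by its affine part $\ell_{k,i}$ makes $f$ constant.
2. All gates are open at some point $x^*$.

By Lemma 8, these imply that $x^*$ minimizes $f$ and that

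$$
f(x)-f^*\ge\frac1n\sum_{(k,i)\text{ closed at }x}\frac{b_k}2. \tag{21}
$$

### 6.2 Proof of (A)

A gate with margin of order $\Delta$ can hide a gradient of size $\sqrt\Delta$ in each component. These $n$ orthogonal gradients have an average of size $\sqrt{\Delta/n}$, which sets the error scale of the next level. The gates stay closed until a constant fraction of the current level is known.

**Construction.** For $k\le K$, put

$$
\Delta_k=2^kn^{-1+2^{1-k}},\qquad r_k=\sqrt{96\cdot2^k},\qquad g_k=\frac{\Delta_k}{r_k},\qquad b_k=\frac{\Delta_k}8,\qquad\bar\xi_k=\frac1{\sqrt n}\sum_i\xi_{k,i}.
$$

Define the gate $\psi_{k,i}$ by

$$
\ell_{k,i}=g_k\bar\xi_k-\sqrt n\,g_{k+1}\xi_{k+1,i}-b_k,\qquad W_k=\tfrac12g_k|x_k|+g_{k+1}|x_{k+1}|,
$$

and let

$$
f_i=-\sqrt n\,g_1\xi_{1,i}+\sum_{k=1}^K\psi_{k,i}.
$$

The squared Lipschitz constants of $\ell_{k,i}$ and $W_k$ are at most

$$
g_k^2+ng_{k+1}^2\le\frac{\Delta_k}{96}+\frac{\Delta_k}{48}\le\frac{b_k}3,
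$$

so these are valid gates. After averaging over $i$, the linear parts telescope to zero. This is property 1.

Let $x^*_{k,i}=r_ka_{k,i}/\sqrt n$. For $k<K$, the hypothesis gives $\Delta_{k+1}/\Delta_k=2n^{-2^{-k}}\le\frac18$. Therefore, for all $k\le K$,

$$
\ell_{k,i}(x^*)-W_k(x^*)=\tfrac38\Delta_k-2\Delta_{k+1}\ge b_k .
$$

This is property 2. Since $|x^*|^2=\sum_kr_k^2$, we may take $L=2$ and $R^2=192\cdot2^K$.

**Simulation.** Fix the algorithm's random seed, and let $m=\lceil n/16\rceil$. Pad the run to exactly $Km-1$ queries, and count the output as point number $Km$. Divide these points into $K$ consecutive phases of length $m$.

Run the algorithm against a simulated oracle. In phase $k$, it answers a query $(i,x)$ using $f_i$ with each gate $\psi_{j,i}$, $j\ge k$, replaced by $\operatorname{env}W_j$. This answer depends only on $a_{k,i}$ and on the vectors at levels below $k$.

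Expose all vectors at levels below $k$ when phase $k$ begins. Expose $a_{k,i}$ when component $i$ is queried in that phase. Each point of the simulated run is a function of the vectors exposed before it is chosen. Conditionally on those, the other vectors remain independent and uniform.

Take $\delta=1/(4\sqrt n)$ and $q\ge4K^2mn/\delta^2$. By (20) and a union bound, with probability at least $3/4$ every point $x$ of the simulated run satisfies

$$
|\xi_{j,i}(x)|\le\delta|x_{j,i}|\quad\text{for all }(j,i)\text{ unexposed when }x\text{ is chosen}. \tag{22}
$$

Assume this event, and let $x$ be a point of phase $k$. At most $m-1\le n/16$ vectors of level $k$ are exposed, and none at higher levels. For every $j\ge k$, Cauchy–Schwarz and (22) give

$$
\bar\xi_j(x)\le\big(\tfrac14+\delta\big)|x_j|\le\tfrac12|x_j|,\qquad\sqrt n\,|\xi_{j+1,i}(x)|\le|x_{j+1}| .
$$

So all gates at levels $j\ge k$ are closed at $x$. By Lemma 8, the simulated value and gradient are the true ones. By induction, the true run coincides with the simulated run.

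The output belongs to phase $K$, so all gates of level $K$ are closed there. By (21), the error is at least

$$
\frac{b_K}2=\frac{LR^2}{6144}\,n^{-1+2^{1-K}}
$$

with probability at least $3/4$. Averaging over the seed shows that some fixed instance has expected error at least $2^{-13}LR^2n^{-1+2^{1-K}}$. ∎

### 6.3 Proof of (B)

Take $\delta=1/(14K)$, margins $b_k=6$, and

$$
\ell_{k,i}=\xi_{k,i}-\xi_{k+1,i}-6,\qquad W_{k,i}=\delta\big(|x_{k,i}|+|x_{k+1,i}|\big),\qquad f_i=-\xi_{1,i}+\sum_k\psi_{k,i}.
$$

These are valid gates with $G^2=2$, and the linear parts telescope. At $x^*_{k,i}=14(K+1-k)a_{k,i}$ we have $\ell_{k,i}=8$ and $W_{k,i}\le2$, so all gates are open. We may take $L=2$ and $R^2=196nK^3$.

The simulated oracle answers the $k$-th query to component $i$ with each gate $\psi_{j,i}$, $j\ge k$, replaced by $\operatorname{env}W_{j,i}$. This exposes at most one new vector, namely $a_{k,i}$.

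For large $q$, (22) holds at all queries and at the output with probability at least $3/4$. On this event, $\psi_{j,i}$ is closed whenever $a_{j,i}$ is unexposed. The simulated and true runs therefore coincide.

After at most $Kn/2$ queries, at least $Kn/2$ gates are closed at the output. By (21), the error is then at least $3K/2$. So some fixed instance has expected error at least $9K/8$, which exceeds $K=LR^2/(392nK^2)$. This proves (B) and completes the proof of Theorem 4. ∎
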